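\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\diam}{diam}

\title[Brownian burglars in high dimensions]{Brownian burglars in high dimensions: an all-or-nothing transition at the critical intensity}
\author{Claude}
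\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a Brownian motion and a Brownian loop-soup of intensity $\nu$ on the cable-graph of $\Z^d$, conditionally on their total occupation time field. When $d\ge7$, the conditional law undergoes an all-or-nothing transition at $\nu=1/2$. For $\nu\le 1/2$, the field determines the Brownian trajectory at large scales. For every $\nu>1/2$, the law of the field is absolutely continuous with respect to that of the loop-soup alone, and the conditioned trajectory converges to an unconditioned Brownian motion. In this phase, the large loops of the loop-soup are also asymptotically independent of its occupation field. In dimensions $3$ and $4$, the Brownian motion can be detected at every intensity.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a Brownian motion started from the origin on the cable-graph of $\Z^d$, $d\ge3$, and let $L$ be its total local time field. Let $\mathcal L$ be an independent Brownian loop-soup of intensity $\nu\ge0$, with occupation time field $\Lambda$. We use the normalization in which $2\Lambda$ is a squared Gaussian free field at the critical intensity $\nu=1/2$ \cite{LJ,Lu}. The fields $\Lambda$ and $\Lambda+L$ record how much time has been spent at each point, but not by whom, nor in which order. How much of the trajectories can be recovered from them?

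On the line, the conditional law of the Brownian motion given the total field is that of a \textbf{Brownian burglar}. It was described by Warren and Yor \cite{WY} when $\nu=0$ (see also Aldous \cite{Al}), by Lupu, Sabot and Tarr\`es \cite{LST2} when $\nu=1/2$, and by A\"id\'ekon, Hu and Shi \cite{AHS} for general intensities. Dremaux \cite{Dr} recently constructed and characterized the whole family of burglars. He deduced a description of the loop-soup given its occupation field, and showed that $\nu=1/2$ is the self-dual point of the family. Related inversions are known on trees \cite{LZ} and, for $\nu=1/2$, on general graphs \cite{ST,LST1}.

These works express the conditional law as a self-interacting process. They do not say how this process behaves at large scales on a lattice, or how much randomness survives the conditioning. The answers in higher dimensions that we know of concern $\nu=1/2$. Lehmkuehler, Qian and Werner \cite{LQW} showed that the planar field does not determine the trace of the loop-soup. Using Werner's switching identity \cite{W2}, Lupu and Werner \cite{LW} showed that when $d\ge7$, the large cycles in the clusters of $\Lambda$ converge to a Brownian loop-soup with twice the critical intensity, and that half of them come from actual loops. So at criticality, the field locates each large loop, up to a coin toss.

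\medskip

We show that in high dimensions, this information disappears entirely as soon as $\nu>1/2$. The first question is whether one can tell that there is a burglar at all. Let $\bP$ be the law of $\Lambda$ and $\bQ$ the law of $\Lambda+L$.

\begin{theorem}[Detection of the burglar]\label{thm:detect}
\leavevmode
\begin{enumerate}
\item If $d\in\{3,4\}$, or if $\nu\le1/2$, then $\bQ$ and $\bP$ are mutually singular.
\item If $d\ge7$ and $\nu>1/2$, then $\bQ$ is absolutely continuous with respect to $\bP$.
\end{enumerate}
\end{theorem}

In the second case, an observer who knows the field at every point of every cable still cannot detect an infinite trajectory. In particular, the loop-soup can be coupled with a Brownian motion so that, with positive probability, the cluster of the origin contains every edge crossed by this Brownian motion. For $d\ge7$, this strengthens the theorem of Chang, Du and Li \cite{CDL} that the loop-soup percolates when $\nu>1/2$. It contrasts with the theorem of Berger and Peres \cite{BP} that a simple random walk which perturbs an i.i.d.\ scenery can be detected in every dimension (see \cite{ACHZ} for related problems).

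The next result identifies the scaling limit of the burglar. Let $B^{(n)}_t=\sqrt{d/2}\,B_{n^2t}/n$ for $t\in[0,1]$. Without conditioning, $B^{(n)}$ converges in law to a standard Brownian motion $\beta$ in $\R^d$.

\begin{theorem}[Scaling limit of the burglar]\label{thm:scaling}
Let $d\ge7$.
\begin{enumerate}
\item If $\nu\le1/2$, there are measurable maps $\Gamma_n$ such that $\|B^{(n)}-\Gamma_n(\Lambda+L)\|_\infty\to0$ in probability.
\item If $\nu>1/2$, then for every bounded Lipschitz function $f$ on $C([0,1],\R^d)$,
$$\E\big[f(B^{(n)})\,\big|\,\Lambda+L\big]\longrightarrow\E[f(\beta)]\qquad\text{in }L^1.$$
\end{enumerate}
\end{theorem}

Finally, we treat the loop-soup itself. We encode a loop $\gamma$ with local time profile $\ell_\gamma$ by its rescaled occupation measure
$$\ell^{(n)}_\gamma=n^{-2}\sum_{x\in\Z^d}\ell_\gamma(x)\,\delta_{x/n}.$$
Only the orientation is lost in the limit, since Brownian loops in $\R^d$ are simple when $d\ge4$. Let $\M$ be the locally compact space of finite measures on the one-point compactification of $\R^d$, with the weak topology. Let $\M^*$ be the open set of measures whose support contains at least two points of $\R^d$.

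\begin{theorem}[Disintegration of supercritical loop-soups]\label{thm:loops}
Let $d\ge7$ and $\nu>1/2$. For $f\ge0$ continuous with compact support in $\M^*$, set $\N_n(f)=\sum_{\gamma\in\mathcal L}f(\ell_\gamma^{(n)})$. Then
$$\E\big[e^{-\N_n(f)}\,\big|\,\Lambda\big]-\E\big[e^{-\N_n(f)}\big]\longrightarrow0\qquad\text{in }L^1.$$
\end{theorem}

So conditioning on $\Lambda$ has no effect on the scaling limit of the loop-soup. By the result of \cite{LW} recalled above, this fails at $\nu=1/2$. Our method does not decide whether the burglar can be detected when $d\in\{5,6\}$ and $\nu>1/2$, and we leave this open.

\medskip

Here is the idea of the proofs. We split the loop-soup into a critical part and a surplus of intensity $\nu-1/2$. By Dynkin's isomorphism, adding a path to the critical part amounts to reweighting it on the event that the endpoints of the path are in the same cluster. This is the fact behind the switching identity. When $d\ge7$, a box of size $n$ contains about $n^{d-6}$ large clusters \cite{W1}, so one cluster can hide among the others.

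The obstacle is that an infinite path, or a closed one, creates a cluster unlike all the others. We use the surplus to cut the path. The local time of a short straight piece of path can be attributed to small loops of the surplus, and after this, the critical part sees only finite open-ended paths. One cut is enough for a loop. For the infinite path, we remove one range of scales at a time, with a summable cost in total variation. The resulting behaviour resembles that of a directed polymer in weak disorder \cite{CY}, but here it holds all the way down to the critical point.

\medskip

Section \ref{sec:form} sets up the formalism and proves the two lemmas that cut and hide paths. Section \ref{sec:hide} treats the supercritical burglars, and Section \ref{sec:visible} the phases where the burglar is visible. Section \ref{sec:loops} proves Theorem \ref{thm:loops}.

\section{Formalism and hiding of paths}\label{sec:form}

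\subsection{Paths, loops and fields}
We view the cable-graph as the union in $\R^d$ of the unit edges of $\Z^d$. The process $B$ has generator $\dd^2/\dd x^2$ on the edges, and local times are taken with respect to length. The letters $u,v,x,y,z$ denote vertices. We write $|A|$ for the number of vertices in a set $A$, and $U(x,\rho)$ for the open Euclidean ball, with $U(x,0)=\emptyset$.

Let $\tau_s$ be the inverse of the total local time of $B$ at the vertices, and let $L^s$ be the local time field at time $\tau_s$. Then $X_s=B_{\tau_s}$ is a random walk that jumps along each edge at rate $1$, and $\tau_s/s\to d$ almost surely. Let $G(x,y)=G(y-x)$ be its Green's function. We use the standard bounds
\begin{equation}\label{eq:conv}
G^{*j}(x)\lesssim(1+|x|)^{2j-d}\qquad\text{for }2j<d.
\end{equation}
The constants in $\lesssim$ may depend on $d$, $\nu$ and on fixed test functions.

For a path or loop $\pi$, we write $\ell_\pi$ for its local time profile on the cable-graph, and $z\in\pi$ if it visits the vertex $z$. The measure on paths from $x$ to $y$ is
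$$\mu^{x,y}=\int_0^\infty\Pb_x\big(B|_{[0,\tau_s]}\in\cdot\,,\ X_s=y\big)\,\dd s,$$
and has mass $G(x,y)$. The loop-soup is a Poisson process with intensity $\nu\mu$, where the loop measure $\mu$ is such that $\ell_\gamma(x)\mu(\dd\gamma)$ is the unrooted version of $\mu^{x,x}$. The field $\Lambda$ is continuous. At the vertices it has mean $\nu G(0)$, covariance $\nu G(x,y)^2$ and exponential tails \cite{LJ,Lu}.

For a bounded $k:\Z^d\to[0,\infty)$, let $\mu_k$ and $\mu_k^{x,y}$ be these measures weighted by $\exp(-\sum_zk(z)\ell(z))$. For a constant $m>0$, let $G_m$ be the corresponding Green's function and $T_m$ an independent exponential variable with rate $m$. Then $m\sum_y\mu_m^{0,y}$ is the law of $B$ stopped at time $\tau_{T_m}$.

The \emph{clusters} of a continuous field $f\ge0$ are the connected components of $\{f>0\}$. We write $x\lra y$ if $x$ and $y$ are in the same cluster, and call an edge \emph{open} if $f>0$ on it. Edges crossed by a path $\pi$ are open for $\ell_\pi$. For a signed measure, $\|\cdot\|$ is the supremum of the integrals of functions bounded by $1$.

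\subsection{The critical intensity}
Let $D$ be an open subset of the cable-graph. A \emph{$(k,D)$-field} is the occupation field $F$ of the loops contained in $D$ in a Poisson process with intensity $\mu_k/2$. Let $G_{k,D}$ be the corresponding Green's function and $\varphi=\sqrt{2F}$. By \cite{Lu}, multiplying $\varphi$ by independent uniform signs on the clusters gives the Gaussian free field with covariance $G_{k,D}$. We use the following known facts.

\begin{enumerate}
\item[(I)] \emph{Two-point function} \cite{Lu}. All clusters are bounded, and for $x,y\in D$,
$$\Pb(x\lra y)=\frac2\pi\arcsin\frac{G_{k,D}(x,y)}{\sqrt{G_{k,D}(x,x)G_{k,D}(y,y)}}.$$
In particular, $\Pb(x\lra y)\lesssim G_m(x,y)$ when $k\ge m$ and $m\in[0,1]$.
\item[(II)] \emph{Dynkin's isomorphism} (see \cite{LJ,MR}), with the signs averaged out. For measurable $g\ge0$,
$$\E\big[\varphi_x\varphi_y\1_{x\lra y}\,g(F)\big]=\int_{\{\pi\subset D\}}\E[g(F+\ell_\pi)]\,\mu_k^{x,y}(\dd\pi).$$
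\item[(III)] \emph{Markov property} \cite{Lu}. Given the cluster $\K$ of a vertex and the field on $\K$, the field outside $\K$ is a $(k,D\setminus\overline\K)$-field.
\item[(IV)] \emph{One-arm estimate} \cite[Theorem 1.1]{CD}. If $d\ge7$, then $\Pb(0\lra\partial U(0,r))\lesssim r^{-2}$. This is stated there for $k=0$ on the whole graph, and the general case follows by monotonicity.
\end{enumerate}

Let $\pi$ be a path between two vertices, independent of $F$, and let $\K$ be its cluster for $F+\ell_\pi$. The profile $\ell_\pi$ vanishes on edges that have no visited endpoint. Following an open path from $x\in\K$ up to the first visited vertex, we get:
\begin{equation}\label{eq:attach}
\begin{gathered}
\text{there are $z\in\pi$ and $y$ such that $x\lra y$ for $F$,}\\
\text{and either $y=z$ or $yz$ is an open edge for $F+\ell_\pi$.}
\end{gathered}
\end{equation}
By (I), when $k\ge m$ this gives
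\begin{equation}\label{eq:cluster}
\Pb(x\in\K\mid\pi)\lesssim\sum_{z\in\pi}G_m(z,x).
\end{equation}

\subsection{Steps and blocks}\label{sec:blocks}
In this subsection $\nu>1/2$. Cut $B$ at the times $\tau_s$, where $s$ runs over an independent Poisson process with rate $1$. We call the resulting pieces $\xi_1,\xi_2,\dots$ the \emph{steps}. They join vertices and are i.i.d.\ up to translation. A geometric number of steps with parameter $m$ gives $B$ stopped at $\tau_{T_m}$. Also, $\mu^{x,y}$ is the sum over $j\ge1$ of the laws of $j$ steps from $x$, restricted to ending at $y$.

The next lemma says that a step can pass for a loop of the surplus. Let $\mathcal E$ be the set of loops that visit the vertices $0$ and $e_1$ and no others.

\begin{lemma}[Imitating a step]\label{lem:step}
There are $\lambda\in(0,1)$ and a function $h$ on steps from $0$, with $0\le h\le1/\lambda$ and $\E[h(\xi_1)]=1$, such that:
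\begin{enumerate}
\item $h$ vanishes unless the step ends at $e_1$ and visits no vertex other than $0$ and $e_1$;
\item the law $\sigma$ of $\ell_{\xi_1}$ under $h\cdot\Pb$ satisfies $\lambda\sigma\le(\nu-\frac12)\,\mu(\gamma\in\mathcal E,\ \ell_\gamma\in\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider either a step as in (1) or a loop in $\mathcal E$. Let $a,b$ be its local times at $0,e_1$, and let $j$ be its number of crossings of $[0,e_1]$. For steps, $(a,b)$ has a positive density on $(0,\infty)^2$ on each event $\{j=1\},\{j=3\},\dots$. For loops, the same holds for $j=2,4,\dots$.

Given $(a,b,j)$, the excursions away from the vertices are described in the same way in both cases \cite[Section 2]{Lu}. The profiles on the different edges are independent, and their laws on the edges other than $[0,e_1]$ depend only on $(a,b)$. On $[0,e_1]$, twice the profile is the sum of three independent squared Bessel bridges: one of dimension $0$ from $2a$ to $0$, one of dimension $0$ from $0$ to $2b$, and one of dimension $2j$ from $0$ to $0$. Call the law of this sum $R_j$.

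By the Pitman--Yor decomposition \cite{PY}, the squared Bessel bridge of dimension $2$ from $2a$ to $2b$ is a mixture with positive weights of $R_1,R_3,\dots$. The bridge of dimension $4$ is such a mixture of $R_2,R_4,\dots$. These two bridges stay positive and have mutually absolutely continuous laws \cite[Chapter XI]{RY}.

It follows that the law of $\ell_{\xi_1}$, restricted to the event in (1), has a density $p$ with respect to $(\nu-\frac12)\mu(\gamma\in\mathcal E,\ell_\gamma\in\cdot)$. On this event, take $\lambda h=\min(1,1/p(\ell_{\xi_1}))$, where $\lambda$ is the normalizing constant.
\end{proof}

The translates of $\mathcal E$ are disjoint. By thinning the surplus, we therefore obtain independent Poisson processes of profiles $N_x$, $x\in\Z^d$, whose intensities are the translates of $\lambda\sigma$. They are independent of the remaining loops. Let $N=(N_x)$, and let $\Lambda_N$ be its contribution to $\Lambda$.

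Given an integer $K$, a \emph{block at $u$} is a sequence of $K$ independent steps with law $h\cdot\Pb$, started from $u$. It ends at $u+Ke_1$. We extend $h$ by translation invariance and put
$$H_t=\prod_{j=1}^Kh(\xi_{t+j}),\qquad\Xi_u=\prod_{j=0}^{K-1}\frac{\#N_{u+je_1}}{\lambda}.$$
Thus $\E[H_t]=\E[\Xi_u]=1$ and $H_t\le\lambda^{-K}$. By the Mecke formula for Poisson processes,
\begin{equation}\label{eq:mecke}
\begin{gathered}
\text{adding to $N$ the $K$ profiles of an independent block at $u$}\\
\text{amounts to weighting the law of $N$ by $\Xi_u$.}
\end{gathered}
\end{equation}

Fix $\kappa=1/100$. For small $m>0$, we always take $K=\lfloor c_0\log(1/m)\rfloor$. The $p$-th moment of $\Xi_u$ is at most $C_p^K$, even after a block has been added to $N$. By Markov's inequality with $p=(3d+2)/\kappa$, we can therefore fix $c_0>0$ so small that
\begin{equation}\label{eq:Xi}
\lambda^{-K}\le m^{-\kappa},\qquad\E[\Xi_u^2]\le m^{-\kappa},\qquad\Pb\Big(\max_{|u|\le m^{-3}}\Xi_u>m^{-\kappa}\Big)\lesssim m,
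\end{equation}
where the last bound also holds after adding a block. Each $\Xi_u$ is independent of all but at most $2K$ of the others.

\subsection{Hiding a path among many clusters}
Fix $k$, $D$, a radius $\rho\ge0$ and weights $a(x,y)\ge0$. Suppose that the measure on paths
$$M(\dd\pi)=\sum_{x,y}a(x,y)\,\1_{\{\pi\not\subset U(y,\rho)\}}\,\mu_k^{x,y}(\dd\pi)$$
has finite mass $|M|$. Let $\K$ be a cluster of a field $f$. A pair $(x,y)$ of vertices of $\K$ is \emph{separated} if no path in $\K\cap U(y,\rho)$ joins $x$ to $y$. When $\rho=0$, all pairs are separated. The \emph{share} of $\K$ is
$$Z(\K)=\sum_{(x,y)\text{ separated}}a(x,y)\sqrt{2f(x)}\sqrt{2f(y)}.$$

Let $F$ be a $(k,D)$-field and let $\eps>0$. We call $(\pi,F)$ \emph{good} if $\pi\subset D$, the endpoints of $\pi$ are separated for $F+\ell_\pi$, and their cluster for this field has share at most $\eps$. Let $\Delta$ be the mass under $M\otimes\Pb$ of the pairs that are not good.

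\begin{lemma}[Hiding lemma]\label{lem:hide}
We have
$$\Big\|\int\law(F+\ell_\pi)\,M(\dd\pi)-|M|\law(F)\Big\|\le\Delta+\sqrt{|M|(\eps+\Delta)}.$$
\end{lemma}

\begin{proof}
Let $W$ be the sum of the shares of the clusters of $F$, and $W_\eps$ the sum of those shares that are at most $\eps$. If a path from $x$ to $y$ stays in $U(y,\rho)$, then $(x,y)$ is not separated for $F+\ell_\pi$. So (II) has two consequences. First, $\E[W]\le|M|$, and this holds for every domain $D$. Second, the law of $F+\ell_\pi$ restricted to the good pairs has density $W_\eps$ with respect to the law of $F$. In particular $\E[W_\eps]=|M|-\Delta$.

We now expand $W_\eps^2$ as a sum over pairs of clusters. The diagonal terms add up to at most $\eps W_\eps$. In the other terms, write the share of the first cluster as a sum over $(x,y)$, and condition on the cluster of $x$ and the field on it. By (III) and the first consequence above, the sum of the shares of all other clusters has conditional mean at most $|M|$. Hence $\E[W_\eps^2]\le(\eps+|M|)\E[W_\eps]$, and
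$$\E\big[(W_\eps-|M|)^2\big]\le\eps\,\E[W_\eps]+|M|\big(|M|-\E[W_\eps]\big)\le|M|(\eps+\Delta).$$
The pairs that are not good contribute at most $\Delta$ to the norm.
\end{proof}

\section{The supercritical burglars}\label{sec:hide}

Throughout this section, $d\ge7$ and $\nu>1/2$. Let $\bQ_m$ be the law of $\Lambda+L^{T_m}$.

\subsection{Removing one range of scales}
The following estimate says that the field reveals neither where the burglar stopped, nor whether it ran for a time of order $1/m$ or $1/m^{5/4}$.

\begin{proposition}\label{prop:scale}
Let $m$ be small and $m'=m^{5/4}$. For every $\psi:\Z^d\to[0,1]$,
$$\Big\|\E\big[\psi(X_{T_{m'}});\ \Lambda+L^{T_{m'}}\in\cdot\,\big]-\E[\psi(X_{T_{m'}})]\,\bQ_m\Big\|\lesssim\big(\log(1/m)\big)^{-1/2},$$
uniformly in $\psi$.
\end{proposition}

\begin{proof}
\emph{Step 1: inserting a block.} Let $\Pi$ be the concatenation of three pieces, independent up to translation:
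\begin{itemize}
\item a path $\pi_1$ from $0$, made of a geometric number of steps with parameter $m$, whose endpoint we call $u$;
\item a block at $u$, which ends at $v=u+Ke_1$;
\item a path $\pi_2$ from $v$, made of a geometric number of steps with parameter $m'$.
\end{itemize}
Compare $\Pi$ with a path made of a geometric number of ordinary steps with parameter $m'$. On sequences of $j$ steps, the density of the former with respect to the latter is
$$\Theta_j=m(1-m')^{-K-1}\sum_{t=1}^{j-K-1}q^{t-1}H_t,\qquad q=\frac{1-m}{1-m'}.$$
Its mean is $(1-m')^{-K}\frac m{m-m'}(1-q^{(j-K-1)_+})$. On average over $j$, this differs from $1$ by $O(Km'+m'/m)$. Since $H_t$ and $H_{t'}$ are independent when $|t-t'|\ge K$, the variance of $\Theta_j$ is $O(K\lambda^{-K}m)$. By \eqref{eq:Xi}, the two laws are at distance $O(m^{1/4})$.

It is therefore enough to compare $\E[\psi(X_{T_{m'}})]\,\bQ_m$ with the law of $\Lambda+\ell_\Pi$ weighted by the value of $\psi$ at the endpoint of $\Pi$.

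\smallskip
\emph{Step 2: exploring the first cluster.} Split the loop-soup according to
$$\nu\mu=\tfrac12\mu_m+\tfrac12(\mu_{m'}-\mu_m)+\tfrac12(\mu-\mu_{m'})+(\nu-\tfrac12)\mu.$$
Let $F$ be the field of the first part, let $\C$ be the cluster of $0$ for $F+\ell_{\pi_1}$, and set $\Phi=(F+\ell_{\pi_1})\1_\C$. Let $D$ be the complement of $\overline\C$. By (II),
\begin{equation}\label{eq:tilt}
\E\big[g(F+\ell_{\pi_1},u)\big]=m\sum_x\E\big[\varphi_0\varphi_x\1_{0\lra x}\,g(F,x)\big].
\end{equation}
The weight on the right depends only on the field on the cluster of $0$. So given $\Phi$, the endpoint $u$ has law
$$w(x)=\frac{\sqrt{2\Phi(x)}}S,\qquad S=\sum_x\sqrt{2\Phi(x)},$$
and by (III), $F+\ell_{\pi_1}-\Phi$ is an $(m,D)$-field independent of $u$. Adding to it the loops of the second part that stay in $D$, we get an $(m',D)$-field $F'$. Thus
$$\Lambda+\ell_{\pi_1}=\Phi+F'+\Lambda_N+R,$$
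where $R$ comes from all remaining loops, and $u,F',N,R$ are independent given $\Phi$. This sum has law $\bQ_m$. The field $\Lambda+\ell_\Pi$ is obtained from it by adding the block to $N$ and $\ell_{\pi_2}$ to $F'$.

\smallskip
\emph{Step 3: hiding the second path.} By \eqref{eq:mecke}, adding the block amounts to weighting by $\Xi_u$. So given $(\Phi,N)$, we apply Lemma \ref{lem:hide} to $F'$, with $k=m'$, $\rho=0$, $\eps=m^{1/6}$ and
$$a(x+Ke_1,y)=w(x)\,\Xi_x\,m'\,\psi(y).$$
Put $\bar\psi(x)=\E_x[\psi(X_{T_{m'}})]$. Then $|M|=\sum_xw(x)\Xi_x\bar\psi(x+Ke_1)$, and $\E|M|\le1$. After averaging over $(\Phi,N)$ with the Cauchy--Schwarz inequality, the distance that we want to bound is at most
\begin{equation}\label{eq:three}
\delta+\sqrt{\eps+\delta}+\E\big||M|-\bar\psi(0)\big|,\qquad\delta=\Pb(\pi_2\not\subset D)+\Pb(Z(\K)>\eps).
\end{equation}
Here $\K$ is the cluster of $\pi_2$ for $f=F'+\ell_{\pi_2}$, and its share is computed with the block added to $N$:
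\begin{equation}\label{eq:share}
Z(\K)\le\Big(\sum_{x\in\C,\ x+Ke_1\in\K}w(x)\,\Xi_x\sqrt{2f(x+Ke_1)}\Big)\Big(m'\sum_{y\in\K}\sqrt{2f(y)}\Big).
\end{equation}

\smallskip
\emph{Step 4: the two paths avoid each other.} By time reversal, $\Pb(u+x\in\pi_1)\lesssim G_m(x)$. So \eqref{eq:cluster} gives
\begin{equation}\label{eq:dens}
\Pb(u+x\in\C)\lesssim G_m^{*2}(x),\qquad\Pb(v+x\in\K\mid\Phi,u)\lesssim G_{m'}^{*2}(x).
\end{equation}
If $\pi_2$ meets $\overline\C$, then it visits a vertex within distance $1$ of a vertex of $\C$. Since $\pi_2-v$ is independent of $(\C,u)$, \eqref{eq:conv} yields
$$\Pb(\pi_2\not\subset D)\lesssim\sum_xG^{*2}(x)\,G(x-Ke_1)\lesssim K^{6-d}\le K^{-1}.$$

\smallskip
\emph{Step 5: the share is small.} Let $I$ be the number of $x\in\C$ with $x+Ke_1\in\K$. By \eqref{eq:dens}, $\E|\C|\lesssim m^{-2}$ and $\E|\K|\lesssim m'^{-2}$. Using $\Pb(X_s=0)\lesssim(1+s)^{-7/2}$, we also get
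$$\E[I]\lesssim\sum_xG_m^{*2}(x)G^{*2}(x)\lesssim\int_0^\infty\!\!\int_0^\infty\frac{s\,t\,e^{-ms}}{(1+s+t)^{7/2}}\,\dd t\,\dd s\lesssim m^{-1/2}.$$
So outside an event of probability $O(m^\kappa)$,
$$|\C|\le m^{-2-\kappa},\qquad|\K|\le m'^{-2}m^{-\kappa},\qquad I\le m^{-1/2-\kappa}.$$
In that case $\C$ and $\K$ lie in $U(0,m^{-3})$. By \eqref{eq:Xi} and the exponential tails of local times, we may also assume that $\Xi$, $\sqrt{2\Phi}$ and $\sqrt{2f}$ are at most $m^{-\kappa}$ at all vertices of this ball.

We still need a lower bound on $S$. Let $s=m^{-2+\kappa}$ and $r=s^{1/4}$. We apply \eqref{eq:tilt}, and distinguish whether or not the cluster of $0$ reaches $\partial U(0,r)$. By (II), (IV) and the Gaussian tail of $\varphi_0$,
\begin{align*}
\Pb(S\le s)&\le m\sum_{|x|<r}G(x)+ms\,\E\big[\varphi_0;\ 0\lra\partial U(0,r)\big]\\
&\lesssim mr^2+msr^{-2}\log r\lesssim m^{\kappa/3}.
\end{align*}
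Inserting these bounds in \eqref{eq:share}, we find that with probability $1-O(m^{\kappa/3})$,
$$\max_xw(x)\le m^{2-2\kappa},\qquad Z(\K)\le\big(m^{-1/2-\kappa}\,m^{2-2\kappa}\,m^{-2\kappa}\big)\big(m^{-5/4}\,m^{-2\kappa}\big)=m^{1/4-7\kappa}\le\eps.$$
Together with Step 4, this gives $\delta\lesssim K^{-1}$.

\smallskip
\emph{Step 6: the mass is almost constant.} Given $\Phi$, the variable $|M|$ has mean $\E[\bar\psi(v)\mid\Phi]$ and variance at most $2Km^{-\kappa}\max_xw(x)$. By Step 5, it is therefore within $O(m^{\kappa/3})$ of this conditional mean in $L^1$.

The laws of $X_s$ started from $x$ and from $0$ are at distance $O(|x|/\sqrt s)$. Hence $|\bar\psi(x)-\bar\psi(0)|\lesssim|x|\sqrt{m'}$. As $\E|v|\lesssim m^{-1/2}$, we get $\E|\bar\psi(v)-\bar\psi(0)|\lesssim m^{1/8}$. So \eqref{eq:three} is $O(K^{-1/2})$.
\end{proof}

\subsection{Absolute continuity}

\begin{proof}[Proof of Theorem \ref{thm:detect}(2)]
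Apply Proposition \ref{prop:scale} with $\psi=1$ along the sequence $m_j=m^{(5/4)^j}$. The errors are $O((4/5)^{j/2}(\log(1/m))^{-1/2})$, so $\bQ_{m_j}$ converges in total variation. By transience, $L^{T_{m_j}}$ coincides with $L$ on any given compact set with probability tending to $1$. The limit is therefore $\bQ$, and
\begin{equation}\label{eq:rate}
\|\bQ-\bQ_m\|\lesssim\big(\log(1/m)\big)^{-1/2}.
\end{equation}
By \eqref{eq:tilt}, $\bQ_m$ is the law of $\Lambda$ under a reweighting of the loop-soup, so $\bQ_m\ll\bP$. Letting $m\to0$ gives $\bQ\ll\bP$.
\end{proof}

\subsection{The invariance principle}

\begin{proof}[Proof of Theorem \ref{thm:scaling}(2)]
Let $g:\R^d\to[0,1]$ be Lipschitz and set $\psi(x)=g(x\sqrt{m'})$. We first show that as $m'\to0$,
\begin{equation}\label{eq:one}
\Big\|\E\big[\psi(X_{T_{m'}});\ \Lambda+L\in\cdot\,\big]-\E[\psi(X_{T_{m'}})]\,\bQ\Big\|\longrightarrow0.
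\end{equation}
Let $m=m'^{4/5}$ and $T=T_{m'}+T_m$, where the two summands are independent. We make three replacements in the first measure in \eqref{eq:one}.
\begin{itemize}
\item By the Markov property at $\tau_{T_{m'}}$, the translation invariance of $\Lambda$ and \eqref{eq:rate}, we can replace $L$ by $L^T$ at a cost $o(1)$.
\item Since $g$ is Lipschitz, we can replace $\psi(X_{T_{m'}})$ by $\psi(X_T)$ at a cost $O(\sqrt{m'/m})$.
\item We can then replace $T$ by $T_{m'}$, because their laws are at distance $O(m'/m)$.
\end{itemize}
Proposition \ref{prop:scale} and \eqref{eq:rate} now give \eqref{eq:one}.

Let $0=s_0<s_1<\dots<s_r$ have i.i.d.\ exponential increments with rate $m'$, and let $Y_j=\sqrt{m'}\,(X_{s_j}-X_{s_{j-1}})$. Take Lipschitz functions $g_1,\dots,g_r$ with values in $[0,1]$. Condition on the path up to time $\tau_{s_{r-1}}$, whose local time is then a fixed function added to the field. By \eqref{eq:one}, we can replace $g_r(Y_r)$ by its mean, with an error $o(1)$ that is uniform over all events for $\Lambda+L$. Repeating this for $r-1,\dots,1$, we get
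$$\E\Big[\prod_jg_j(Y_j)\,\Big|\,\Lambda+L\Big]-\E\Big[\prod_jg_j(Y_j)\Big]\longrightarrow0\quad\text{in }L^1.$$
By tightness and the Stone--Weierstrass theorem, the same holds for any bounded continuous function of $(Y_1,\dots,Y_r)$.

Finally, fix $\theta>0$ and take $m'=d/(\theta n^2)$ and $r=\lceil1/\theta\rceil$. Let $B^{(n,\theta)}$ be the polygonal path that is at $\sqrt{d/2}\,X_{s_j}/n$ at time $j\theta$. It is a fixed continuous function of $(Y_1,\dots,Y_r)$, so the previous statement applies to $f(B^{(n,\theta)})$. By the law of large numbers for $\tau_{s_j}$ and Donsker's theorem, $\|B^{(n,\theta)}-B^{(n)}\|_\infty\to0$ in probability when $n\to\infty$ and then $\theta\to0$. The result follows.
\end{proof}

\section{Phases where the burglar is visible}\label{sec:visible}

\subsection{Detection}

\begin{proof}[Proof of Theorem \ref{thm:detect}(1)]
If $\nu\le1/2$, all clusters of $\Lambda$ are bounded by (I) and monotonicity. The cluster of $0$ for $\Lambda+L$ is unbounded, so the two laws are singular.

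For $d\in\{3,4\}$ we use a weighted sum, in the spirit of \cite{BP}. If $d=3$, let $g(t)=(2+t)^{-2}$ and $b_n=n$. If $d=4$, let $g(t)=(2+t)^{-2}/\log(2+t)$ and $b_n=\log n$. For a field $f$, set
$$Y_n(f)=\sum_{|x|\le2^n}g(|x|)\big(f(x)-\nu G(0)\big).$$
The sum $\sum_yg(|y|)G(x,y)^2$ is $O((1+|x|)^{-1})$ if $d=3$ and $O((1+|x|)^{-2})$ if $d=4$. Hence $\E[Y_n(\Lambda)^2]\lesssim b_n$.

Fix a large $A$, and let $E_j$ be the event that $|X_s|\le A2^j$ for all $s\le4^j$. Then $\Pb(E_j^c)\lesssim A^{-2}$. Considering the time intervals $[4^{j-1},4^j]$, we get
$$Y_n(\Lambda+L)-Y_n(\Lambda)\ge\frac34\sum_{j\ge1,\ A2^j\le2^n}4^jg(A2^j)\1_{E_j}.$$
Without the indicators, the right side is at least $c\,b_n/A^2$ for large $n$. By Markov's inequality, the indicators remove less than half of it with probability $1-O(A^{-2})$. So in probability, $Y_n/b_n^{3/4}$ tends to $0$ under $\bP$ and to $+\infty$ under $\bQ$. Passing to a subsequence proves singularity.
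\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem \ref{thm:scaling}(1)]
We work with the graph of open edges. Call an edge \emph{pivotal} if removing it from the open graph of $\Lambda+L$ leaves $0$ in a finite component. Order these edges by the size of that component. This ordered sequence is a function of $\Lambda+L$. Pivotal edges are crossed by $B$, and their first crossings occur in this order. We show that these crossings occur at an asymptotically constant rate.

Let $(\hat X_i)$ be the successive distinct vertices visited by $B$, and let $\mathsf e_i$ be the edge from $\hat X_i$ to $\hat X_{i+1}$. Extend $B$ to negative times so that its pieces between these visits are i.i.d.\ up to translation. Consider the open graph of the two-sided path together with the loop-soup. Call $i\in\Z$ a \emph{cut time} if removing $\mathsf e_i$ disconnects $\{\hat X_j:j\le i\}$ from $\{\hat X_j:j>i\}$. Call $i$ a \emph{pivotal time} if it is the first crossing of $\mathsf e_i$, and removing $\mathsf e_i$ disconnects $\hat X_{-j}$ from $\hat X_j$ for all large $j$. Cut times are pivotal times. Both sets of times are stationary, and they are ergodic because the loop-soup is ergodic under translations.

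We check that $0$ is a cut time with positive probability. Let $V^-=\{\hat X_j:j\le0\}$ and $V^+=\{\hat X_j:j\ge1\}$. For a large fixed $J$, ask that $\hat X_j=je_1$ for $|j|\le J$. Ask also that $\{\hat X_j:j\ge J\}$ be at graph distance more than $2$ from $V^-$, and $\{\hat X_j:j\le-J\}$ at graph distance more than $2$ from $V^+$. Given the first requirement, the second fails with probability $O(J^{4-d})$. So both hold with positive probability.

On this event, $\mathsf e_0$ is the only edge between $V^-$ and $V^+$, and the sets $A^\pm$ of unvisited neighbours of $V^\pm$ are disjoint. An open path from $V^-$ to $V^+$ that avoids $\mathsf e_0$ must contain a connection from $A^-$ to $A^+$ in the loop-soup alone. By the FKG inequality for Poisson processes, given the walk, there is no such connection with probability at least
$$\prod_{x\in A^-,\ y\in A^+}\big(1-\Pb(x\lra y)\big).$$
By (I), the factors are bounded away from $0$. Moreover $\sum_{x\in V^-,y\in V^+}G(x,y)$ has finite mean, since $G^{*3}(0)<\infty$. So the product is almost surely positive.

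Thus cut times exist, and pivotal times have a deterministic density $\theta>0$. Let $i_0\ge0$ be a cut time. The part of the cluster beyond $\mathsf e_{i_0}$ is the same for the one-sided and the two-sided path. Also, a connected set of open edges that contains finitely many visited vertices is finite, because the clusters of $\Lambda$ are bounded. So apart from finitely many edges, the pivotal edges are exactly the $\mathsf e_i$ with $i>i_0$ a pivotal time.

The time between successive visits has mean $1/2$. Hence the $j$-th pivotal edge is first crossed at time $(1+o(1))j/(2\theta)$, almost surely. Let $\Gamma_n$ be the polygonal path that is, at time $j/(2\theta n^2)$, at the midpoint of the $j$-th pivotal edge multiplied by $\sqrt{d/2}/n$. By the tightness of the rescaled Brownian paths, $\|B^{(n)}-\Gamma_n\|_\infty\to0$ in probability.
\end{proof}

\section{Disintegration of supercritical loop-soups}\label{sec:loops}

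Again $d\ge7$ and $\nu>1/2$. We take $m=n^{-2}$, and $K$ as in Subsection \ref{sec:blocks}. Theorem \ref{thm:loops} will follow from the fact that one additional large loop is invisible.

\begin{proposition}\label{prop:loop}
Let $f\ge0$ be continuous with compact support in $\M^*$. Then $\mu_n(f):=\int f(\ell_\gamma^{(n)})\mu(\dd\gamma)$ is bounded in $n$, and
$$\Big\|\int f(\ell^{(n)}_\gamma)\law(\Lambda+\ell_\gamma)\,\mu(\dd\gamma)-\mu_n(f)\,\bP\Big\|\longrightarrow0.$$
\end{proposition}

\subsection{Estimates on long paths}
Write $G^s(x,y)=(s+|x-y|)^{2-d}$ for $s\ge1$. By the Markov property at the exit time of a ball and the asymptotics of $G$,
\begin{gather}
\mu^{x,y}(\diam\pi\ge s)\lesssim G^s(x,y),\label{eq:long}\\
\mu^{x,y}\big(\pi\not\subset U(y,s)\big)=(c_d+o(1))\,s^{2-d}\quad\text{if $s\to\infty$ and }|x-y|=o(s).\label{eq:exit}
\end{gather}
To estimate the mass of the paths that visit $z$ and later $z'$, we cut them at the first visit of $z$ and the last visit of $z'$. Each of the three portions contributes a factor $G$, or a factor $G^s$ if its diameter is required to be at least $s$.

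For a $(k,D)$-field on the whole graph, we also have
\begin{equation}\label{eq:far}
\Pb\big(x\lra y,\text{ but not within }U(x,s)\big)\lesssim s^{2-d}.
\end{equation}
If $|x-y|\ge s/2$, this follows from (I). Otherwise we may assume $x\neq y$, and we subtract formula (I) in $U(x,s)$ from formula (I) in the whole graph. The Green's functions involved differ by $O(s^{2-d})$, and the argument of the arcsine stays away from $1$.

\subsection{Hiding one loop}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
By compactness, there are $r>0$ and a continuous $\chi:\R^d\to[0,1]$ with compact support, with the following property. For $\ell$ in the support of $f$, the integral $\langle\chi,\ell\rangle$ is bounded below, and the support of $\ell$ contains two points of $\R^d$ at distance more than $3r$. Set $f_1=f/\langle\chi,\cdot\rangle$ and $v=u+Ke_1$. Then $f\mu$ is the unrooted version of $f_1M^0$, where
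$$M^0=n^{-2}\sum_u\chi(u/n)\,\mu^{u,u}.$$
By \eqref{eq:long}, $\mu_n(f)$ is bounded.

\smallskip
\emph{Step 1: inserting a block.} Let $M^1$ be the following measure on rooted loops. The root $u$ has weight $n^{-2}\chi(u/n)$. The loop starts with a block at $u$, and continues with a path $\pi$ distributed according to $\1_{\{\pi\not\subset U(u,rn)\}}\mu^{v,u}$. By \eqref{eq:exit}, $|M^1|\lesssim1$. When $f_1\ne0$, the constraint on $\pi$ holds automatically. So $f_1M^1=f_1H_0M^0$ on loops with more than $K$ steps. We claim that the images of $f_1M^0$ and $f_1M^1$ under the profile map are at distance $o(1)$.

The probability that $j$ steps end at a given vertex is $O(j^{-d/2})$. The probability that they do so with diameter at least $rn$ is $O(n^{-d})$. Indeed, one of the two halves has diameter at least $rn/2$, which has probability $O((j/n^2)^{d/2})$ by Doob's inequality, and the other half gives a factor $O(j^{-d/2})$. So in both measures, the loops whose number of steps is outside $[\delta n^2,n^2/\delta]$ have mass $O(\delta)$.

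For the other loops, we use that $\sum_u\mu^{u,u}$ is invariant under cyclic shifts of the steps, and we average over the first $n$ shifts. Let $x_t$ be the position after $t$ steps. Given the first $n+K$ steps, the remaining ones close the loop with total mass $O_\delta(n^{2-d})$. So the distance is at most
$$C_\delta\,n^{-d}\sum_u\E_u\Big|\frac1n\sum_{t=0}^{n-1}\chi(x_t/n)(H_t-1)\Big|.$$
Terms whose indices differ by at least $K$ are orthogonal, so each expectation is $O((K\lambda^{-K}/n)^{1/2})$. The vertices $u$ at distance more than $n$ from the support of $\chi(\cdot/n)$ contribute $o(1)$ in total, because the walk would have to travel that distance in $n$ steps. This proves the claim.

\smallskip
\emph{Step 2: reduction to the hiding lemma.} Consider the functions $\ell\mapsto e^{-\langle V,\ell\rangle}$, where $V\ge1$ is continuous on the compactification of $\R^d$. They span an algebra that is dense in $C_0(\M)$, by the Stone--Weierstrass theorem. Since $|M^1|\lesssim1$, we may replace $f_1$ by one such function. The contribution of the block to the exponent tends to $0$. So we need to treat the measure $M^V\le M^1$ obtained from $M^1$ by replacing $\mu^{v,u}$ with $\mu_k^{v,u}$, where $k(x)=n^{-2}V(x/n)\ge m$.

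Write $\Lambda=F+\Lambda_N+R$ with independent terms, where $F$ is the field of the loops with intensity $\mu_k/2$. Using \eqref{eq:mecke}, we apply Lemma \ref{lem:hide} given $N$, on the whole graph, with
$$\rho=rn,\qquad\eps=n^{-1/4},\qquad a(u+Ke_1,u)=n^{-2}\chi(u/n)\,\Xi_u,$$
and all other weights zero. The mass $|M|$ has mean $|M^V|$ and variance $O(Km^{-\kappa}n^{-d})$. It therefore remains to show that the pairs $(\pi,F)$ that are not good have mass $o(1)$ under $M^1\otimes\Pb$. The share is now computed with the block added to $N$.

\smallskip
\emph{Step 3: the endpoints are separated.} Let $s=n^{1-\kappa}$. Say that two vertices $z,z'$ are \emph{linked} if they are adjacent, or if a neighbour of $z$ is connected by $F$ to a neighbour of $z'$. This has probability $O(G(z,z'))$. A link is \emph{long} if $z,z'\in U(u,rn)$ and some portion of $\pi$ from $z$ to $z'$ has diameter at least $s$.

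If $\pi$ leaves $U(u,rn)$ and has a long link, then one of its three portions has diameter at least $rn/3$. For a fixed root $u$, the mass of this event is therefore at most a constant times
$$n^{2-d}\sum_{z,z'\in U(u,rn)}G(z,z')\Big(G(v,z)G(z',u)+G^s(z,z')\big(G(v,z)+G(z',u)\big)\Big).$$
This is $O(n^{2-d}(K^{6-d}+n^2s^{4-d}))=o(n^{2-d})$.

Suppose that there is no long link, and that an open path for $F+\ell_\pi$ joins $v$ to $u$ in $U(u,rn)$. Along this path, consecutive vertices of $\pi$ are linked. Choose a visit time for each of them, with the initial time for $v$ and the final time for $u$. The portions of $\pi$ between consecutive chosen times cover $\pi$, and each has diameter less than $s$. So $\pi$ stays in $U(u,rn+s)$. By \eqref{eq:exit}, the paths that leave $U(u,rn)$ but stay in $U(u,rn+s)$ have mass $o(n^{2-d})$. Summing over $u$ shows that the endpoints are separated outside a set of mass $o(1)$.

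\smallskip
\emph{Step 4: the share is small.} Let $\K$ be the cluster of $\pi$ for $F+\ell_\pi$. Let $I$ be the number of $x$ such that $\chi(x/n)>0$ and, with $x'=x+Ke_1$, the pair $(x',x)$ is separated in $\K$. By \eqref{eq:Xi} and the exponential tails of local times, $Z(\K)\le n^{-2+3\kappa}I$ outside a set of mass $o(1)$. It suffices to show that $I\le n^{3/2}$ outside such a set.

Cutting $\pi$ at $z$ and using \eqref{eq:long}, we get
\begin{equation}\label{eq:visit}
\sup_zM^1(z\in\pi)\lesssim n^{2-d},\qquad\sum_zM^1(z\in\pi)\lesssim n^2.
\end{equation}
By \eqref{eq:cluster} and Markov's inequality, we can restrict to the event that $|\pi|\le n^{2+\kappa}$ and $|\K|\le n^{4+2\kappa}$. On this event, we bound the mean contribution to $I$ of three cases. There are $O(n^d)$ possible values of $x$.

(a) Suppose that $x\lra x'$ for $F$. This connection does not occur within $U(x,rn)$. Their cluster for $F$ has at most $n^{4+2\kappa}$ vertices, and $\pi$ comes within distance $1$ of it. By \eqref{eq:far} and \eqref{eq:visit}, the contribution is
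$$O\big(n^d\cdot n^{2-d}\cdot n^{4+2\kappa}\cdot n^{2-d}\big)=O(n^{1+2\kappa}).$$

In the remaining cases, $x$ and $x'$ are in distinct clusters of $F$. Choose $y,z$ for $x$ and $y',z'$ for $x'$ as in \eqref{eq:attach}. By (III), we may bound the probability of the two connections $x\lra y$ and $x'\lra y'$ by a product.

(b) Suppose that $x\lra y$ does not occur within $U(x,rn/4)$, or that the same holds for $x',y'$. By \eqref{eq:far} and (I), the contribution given $\pi$ is
$$O\big(|\pi|^2\cdot n^{2-d}\cdot n^2\big)=O(n^{1+2\kappa}),$$
where the factor $n^2$ comes from summing the Green's function over $x$.

(c) Otherwise, as $(x',x)$ is separated, a portion of $\pi$ between $z$ and $z'$ leaves $U(x,rn)$. It has diameter at least $rn/2$. Put $\zeta=z-z'$. The sum over $x$ of the probabilities of the two connections is $O(G^{*2}(\zeta+Ke_1))$. For fixed $u$ and $\zeta$, the sum over $z$ of the masses of the two outer portions of $\pi$ is $O(G^{*2}(\zeta\pm Ke_1))$. By \eqref{eq:long} and \eqref{eq:conv}, the contribution is at most a constant times
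$$n^{d-2}\sum_\pm\sum_\zeta(n+|\zeta|)^{2-d}\,G^{*2}(\zeta\pm Ke_1)^2\lesssim n.$$

By Markov's inequality, $I\le n^{3/2}$ outside a set of mass $o(1)$. This completes the proof.
\end{proof}

\subsection{The whole loop-soup}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Let $\tilde f=1-e^{-f}$, which also has compact support in $\M^*$. Then
$$e^{-\N_n(f)}=\sum_{j\ge0}\frac{(-1)^j}{j!}\,\Sigma_j,\qquad\Sigma_j=\sum_{\gamma_1,\dots,\gamma_j\in\mathcal L\text{ distinct}}\ \prod_{i=1}^j\tilde f(\ell_{\gamma_i}^{(n)}).$$
We have $\E[\Sigma_j]=(\nu\mu_n(\tilde f))^j$, so the series converges in $L^1$ uniformly in $n$. For $|g|\le1$, the Mecke formula gives
$$\E[g(\Lambda)\Sigma_j]=\nu^j\int\E\big[g(\Lambda+\ell_{\gamma_1}+\dots+\ell_{\gamma_j})\big]\prod_{i=1}^j\tilde f(\ell_{\gamma_i}^{(n)})\,\mu(\dd\gamma_i).$$
Proposition \ref{prop:loop} allows us to remove the loops $\gamma_j,\dots,\gamma_1$ one at a time. Therefore
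$$\E[g(\Lambda)\Sigma_j]=\E[g(\Lambda)]\,\E[\Sigma_j]+o(1),$$
uniformly in $g$. Summing over $j$ and taking the supremum over $g$ proves the theorem.
\end{proof}

\begin{remark}
Adding an independent loop-soup preserves absolute continuity. So in every dimension $d\ge3$, there is a threshold $\nu_c(d)\in[1/2,\infty]$ above which $\bQ\ll\bP$ and below which this fails. Theorem \ref{thm:detect} gives $\nu_c(3)=\nu_c(4)=\infty$, and $\nu_c(d)=1/2$ for $d\ge7$. Our proof of the latter uses $d>6$ in two essential ways. The two sides of a long block must lie in distinct critical clusters, and there must be many large clusters to hide among. Finding $\nu_c(5)$ and $\nu_c(6)$ seems to require a different idea.
\end{remark}

\end{document}
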